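\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dbar}{\bar\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\title[Bounded index and unbounded genus and area]
{Minimal surfaces in spheres with bounded index and unbounded genus and area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the round sphere $S^n$, $n\ge 15$, contains closed immersed minimal
surfaces, none of them multiply covered, with uniformly bounded Morse index and
arbitrarily large genus and area. After an arbitrarily small conformal change of
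the metric the surfaces can be taken embedded. We also show that every closed
Riemannian manifold of dimension at least $8$ contains a complete stable minimal
surface. In these dimensions, therefore, no curvature condition bounds the size
of stable minimal disks.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a minimal surface immersed, without branch points, in a
Riemannian manifold $(M^n,g)$. The second variation of its area along a compactly
supported normal field $V$ is
\[
Q(V)=\int_\Sigma |\nabla^\perp V|^2-|\langle A,V\rangle|^2
-\sum_{i=1}^2\langle R(V,e_i)e_i,V\rangle ,
\]
where $A$ is the second fundamental form and $e_1,e_2$ is an orthonormal tangent
frame. The \textit{index} of $\Sigma$ is the largest dimension of a space on
which $Q$ is negative definite, and $\Sigma$ is \textit{stable} if its index is
zero. An immersion of a closed connected surface is \textit{simple} if some point
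of its image has only one preimage. By unique continuation, every minimal
immersion of such a surface is a covering map followed by a simple immersion.

In dimension three the index is known to control the geometry. Chodosh, Ketover
and Maximo \cite{CKM} proved that it bounds the area and genus of a closed
embedded minimal surface in a closed 3-manifold of positive scalar curvature.
Saturnino \cite{Sat} obtained such bounds for embedded surfaces of constant mean
curvature bounded away from zero, in any closed 3-manifold with finite
fundamental group. Recently Caniato \cite{Can} showed that in positive scalar
curvature both bounds are linear, and that they hold for all orientable two-sided
minimal immersions. A linear bound for the topology of minimal hypersurfaces in
positive Ricci curvature had been conjectured by Schoen, Marques and Neves
\cite{Nev}. A local counterpart of these results is the estimate of Schoen and
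Yau \cite{SY}: when the scalar curvature is uniformly positive, no point of a
stable minimal disk lies far from its boundary.

It is natural to ask what remains of this in higher codimension.

\begin{question}\label{question}
Suppose $(M^n,g)$ is closed and positively curved in a strong sense, for
instance a round sphere.
\begin{enumerate}[(a)]
\item Does the index of a closed simple minimal surface bound its area or genus?
\item Is the distance to the boundary bounded in a stable minimal disk?
\end{enumerate}
\end{question}

There is evidence for a positive answer. Spheres contain no closed stable
minimal surfaces \cite{Sim}. The index of a minimal 2-sphere in $S^n$ grows at
least linearly with its area \cite{Kar}. Positive isotropic curvature makes
minimal 2-spheres unstable \cite{MM}, and large minimal tori as well
\cite{Fra,FS}. An estimate as in (b) was proposed for positive isotropic
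curvature by Gromov \cite[\S3]{Gro}. We will show that the answer to both parts
is negative, already in constant curvature.

\begin{theorem}\label{thm:round}
For every $n\ge15$ there are a constant $I<\infty$ and a sequence of simple
minimal immersions of closed connected orientable surfaces into the round sphere
$S^n$, all of index at most $I$, whose area and genus tend to infinity. Their
second fundamental forms are uniformly bounded and their universal covers are
stable.
\end{theorem}

The bounds cannot be recovered from embeddedness together with an open
condition on the ambient curvature that the round metric satisfies.

\begin{theorem}\label{thm:embedded}
Let $n\ge15$. Every $C^\infty$ neighborhood of the round metric on $S^n$ contains
a conformal metric which admits closed connected orientable embedded minimal
surfaces with index at most $I$ and arbitrarily large area and genus.
\end{theorem}

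For part (b) the ambient geometry plays no role at all.

\begin{theorem}\label{thm:stable}
Let $(M^n,g)$ be a complete Riemannian manifold with bounded sectional curvature
and $n\ge8$. There is a stable minimal immersion of the open disk into $M$ whose
induced metric is complete.
\end{theorem}

We know of no earlier example of a complete stable minimal surface in a round
sphere of finite dimension. We do not claim that the dimensions $8$ and $15$ are
optimal, and we do not know if the surfaces in Theorem \ref{thm:round} can be
embedded in the round metric itself. Genus and area grow together in our
examples. So they leave open whether index and area jointly bound the genus in
higher codimension, as they do in dimension three \cite{CKM,Sat}.

\subsection{Outline of the proofs of the main theorems}
On a small scale all our surfaces look like the Abel--Jacobi image in $\C^4$ of a
curve $X$ of genus four. A complex curve is always stable. The main observation
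is that the universal cover of this one is stable with a spectral gap, because
its normal bundle is a stable bundle whose slope is less than half the degree of
the canonical bundle. The gap survives perturbation, and on a small scale it
dominates the ambient curvature. Theorem \ref{thm:stable} follows by
transplanting this disk into $M$.

To obtain closed surfaces we place the curve near a flat torus
$T^8\subset S^{15}$ and solve an equivariant problem on $X$. We then pass to
covers of $X$ of large degree which have no new low eigenvalues. Along these the
index stays bounded, but the surfaces are multiply covered. To remove the
multiplicity we change the periods across one short curve in the cover. This is
a small perturbation in $L^2$, uniformly in the degree, so it can be corrected to
a minimal surface. A computation with periods shows that the result cannot cover
a surface of small genus.

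Deformations of curves in their Jacobians were used by Arezzo and Micallef
\cite{AM} to find stable surfaces in flat tori. Deducing spectral gaps of covers
from strong convergence of permutation representations is the method of Hide and
Magee \cite{HM}. Song \cite{Son} applied strong convergence to harmonic maps and
minimal surfaces in spheres whose dimension tends to infinity.

\subsection{Outline of the paper}
Section \ref{sec:model} treats the Abel--Jacobi curve and surfaces close to it.
In Section \ref{sec:torus} we solve the equivariant problem in $S^{15}$, and in
Section \ref{sec:covers} we deform the solution on large covers and bound the
index. The theorems are proved in Section \ref{sec:proofs}. Appendix
\ref{app:dbar} contains two estimates for $\dbar$, and Appendix \ref{app:covers}
the construction of the covers.

\section{Stability bounds near an Abel--Jacobi curve}\label{sec:model}

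\subsection{The model surface}
Fix a closed non-hyperelliptic Riemann surface $X$ of genus $4$. Its canonical
bundle $K$ has degree $6$, and its universal cover is the upper half-plane
$\HH=\{z=x+iy: y>0\}$. Let $a^0=(a^0_1,\dots,a^0_8)$ be an $L^2$-orthonormal
basis of the real harmonic 1-forms on $X$, and let $f_0:\HH\to\R^8$ be a
primitive of $a^0$.

The Hodge star induces an orthogonal complex structure on $\R^8$, which
identifies it with $H^0(K)^*$. Then $f_0$ is the Abel--Jacobi map, a holomorphic
immersion. Its induced metric $h_0=\sum_j(a_j^0)^2$ and its normal bundle $E$
descend to $X$, and there is an exact sequence
\begin{equation}\label{eq:sequence}
0\to TX\to H^0(K)^*\otimes\mathcal O\to E\to0 .
\end{equation}
Thus $E$ has complex rank $3$ and degree $6$. We need three classical facts.

\begin{enumerate}[(F1)]
\item The tangent lines of $f_0$ define an embedding $X\to\mathbb{CP}^3$. The
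multiplication $\mathrm{Sym}^2H^0(K)\to H^0(K^2)$ is onto, so its kernel has
dimension $10-9=1$ (Noether's theorem, see \cite{ACGH}).
\item The holomorphic bundle $E$ is stable (Paranjape and Ramanan \cite{PR}).
\item A stable bundle $B$ on $X$ has a Hermitian metric whose curvature is a
constant multiple of the hyperbolic area form times the identity (Narasimhan and
Seshadri \cite{NS}, in the form given in \cite{Don}).
\end{enumerate}

Call $\mu=\deg B/(6\operatorname{rank}B)$ the \textit{weight} of a stable bundle
$B$. On $\HH$, the metric in (F3) divided by $y^{2\mu}$ is flat. Hence the lift
of $B$ to $\HH$ has a holomorphic frame in which any norm lifted from $X$ is
uniformly comparable to $y^\mu|\cdot|$. The stable bundles $\mathcal O$, $E$,
$K\otimes E^*$ and $K$ have weights $0$, $\frac13$, $\frac23$ and $1$.

For $n\ge8$ we regard $f_0$ as a map into $\R^n$, with differential $\theta_0$ and
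normal bundle $N=E\oplus\R^{n-8}$. Objects on $X$ are lifted to its covers
without change of notation. Norms are taken with respect to $h_0$, and integrals
over a cover are not normalized by its degree. We fix finitely many smooth
closed disks whose interiors cover $X$ and call their lifts \textit{standard
disks}. Constants $c,C>0$ never depend on the cover.

The second variation $Q_0$ of $f_0$ makes sense on every cover of $X$. By Simons'
formula for complex submanifolds \cite{Sim}, for a section $V=(s,w)$ of $N$,
\begin{equation}\label{eq:simons}
Q_0(V)=c\int|\dbar s|^2+\int|\nabla w|^2 .
\end{equation}
We write
\[
\|V\|_{H^1}^2=\int|\nabla^\perp V|^2+|V|^2,\qquad
q_t(V)=Q_0(V)-t\|V\|_{H^1}^2 .
\]
For $\lambda\in\R^8$ let $\lambda^E$ be its orthogonal projection to $E$, and let
$\T$ be the space of all these sections.

\begin{proposition}\label{prop:gap}
\begin{enumerate}
\item There is a $\delta\in(0,\frac13)$ such that $q_{3\delta}\ge0$ on compactly
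supported sections of $N$ over $\HH$.
\item On sections of $E$ over $X$ the form $Q_0$ is nonnegative with kernel $\T$,
and $\lambda\mapsto\lambda^E$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
The weights of $E$ and $\mathcal O$ lie in $[0,\frac12)$. So \eqref{eq:simons} and
Lemma \ref{lem:hardy} give $Q_0(V)\ge c\int|V|^2$ on $\HH$. Since $f_0$ has
bounded second fundamental form, we also have
$Q_0(V)\ge\int|\nabla^\perp V|^2-C|V|^2$. A convex combination of the two
inequalities gives (1).

By \eqref{eq:simons} the kernel in (2) is $H^0(E)$. In the cohomology sequence of
\eqref{eq:sequence} we have $H^0(TX)=0$. The map
$H^1(TX)\to H^0(K)^*\otimes H^1(\mathcal O)$ is Serre dual to the multiplication
of holomorphic 1-forms, so it is injective by (F1). Hence
$H^0(K)^*\to H^0(E)$ is an isomorphism.
\end{proof}

The next lemma fixes the basis $a^0$ for the rest of the paper.

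\begin{lemma}\label{lem:basis}
The orthonormal basis $a^0$ can be chosen so that the following holds. If
$p\in\R^8$ is nonzero and $\sum p_j=0$, then the trace-free part of
$\sum p_j(a_j^0)^2$ does not vanish identically on $X$.
\end{lemma}

\begin{proof}
Put $\phi_j=a_j^0+i*a^0_j\in H^0(K)$. The trace-free part vanishes if and only if
$\sum p_j\phi_j^2=0$ in $H^0(K^2)$.

Start with a generic orthonormal basis, so that
$\langle *a^0_j,a^0_k\rangle\ne0$ for all $j\neq k$. The tensor
$\sum p_j\,\phi_j\otimes\phi_j\in\mathrm{Sym}^2H^0(K)$ vanishes exactly when the
diagonal endomorphism with entries $p_j$ commutes with $*$. For our basis this
forces all the $p_j$ to be equal, hence zero. This property is preserved if we
move the basis by a unitary transformation of $H^0(K)$.

The complex span $W$ of the eight tensors $\phi_j\otimes\phi_j$ is a proper
subspace of $\mathrm{Sym}^2H^0(K)$, which is an irreducible representation of
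$U(4)$ of dimension $10$. So after a unitary transformation $W$ does not contain
the kernel line in (F1). Multiplication is then injective on $W$.
\end{proof}

\subsection{Surfaces close to the model}
Let $X'$ be any cover of $X$ and $F:X'\to M^n$ a map. In an orthonormal frame of
$F^*TM$, the differential $dF$ is an $\R^n$-valued form $\theta$ and the
connection is $d+\omega$. We say that $F$ is \textit{$\eta$-close to the model}
if, in some such frame,
\[
\|\theta-\theta_0\|_{W^{1,4}(D)}\le\eta\ \text{ on every standard disk }D,
\qquad|\omega|\le\eta,\qquad|R|\le\eta .
\]

\begin{lemma}\label{lem:compare}
There is an $\eta_0>0$ with the following property. Suppose $F$ is minimal and
$\eta_0$-close to the model, and let $P$ be the orthogonal projection of $\R^n$
onto its normal space. Then $P$ maps $N$ isomorphically onto the normal bundle of
$F$, and
\[
Q(PV)\ge q_\delta(V)
\]
for all compactly supported sections $V$ of $N$. In particular the lift of $F$ to
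$\HH$ is stable.
\end{lemma}

\begin{proof}
Let $P_0$ be the projection onto $N$. Since $W^{1,4}(D)\subset C^0(D)$, the induced
metric is within $C\eta_0$ of $h_0$, and $\|P-P_0\|_{W^{1,4}(D)}\le C\eta_0$.
This gives the first claim. For $W=PV=V+(P-P_0)V$ we have
\[
Q(W)=\int|P(dW+\omega W)|^2-|(1-P)(dW+\omega W)|^2+O(\eta_0)|W|^2
\]
in the induced metric, while $Q_0(V)=\int|P_0\,dV|^2-|(1-P_0)\,dV|^2$. H\"older's
inequality and the embedding $H^1(D)\subset L^4(D)$ give
\[
\|dW+\omega W-dV\|_{L^2(D)}\le C\eta_0\|V\|_{H^1(D)} .
\]
Summing over the standard disks, $|Q(W)-Q_0(V)|\le C\eta_0\|V\|^2_{H^1}$. Take
$C\eta_0\le\delta$. The last claim follows from Proposition \ref{prop:gap}.
\end{proof}

\section{Picture near a flat torus}\label{sec:torus}

In this section and the next, $n\ge15$, and $S^{15}\subset\C^8$ is a great sphere
in $S^n$. Let $Y=\{r\in\R^8:\sum r_j=0\}$. For $\epsilon>0$ we use the local
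coordinates $(t,r)\in\R^8\times Y$ on $S^{15}$ given by
\[
Z_j=\sqrt{(1+r_j)/8}\;e^{i\epsilon t_j},\qquad j=1,\dots,8 .
\]
The torus $T^8$ acts isometrically by translating $t$. We multiply the round
metric by $8/\epsilon^2$, which affects neither minimality nor the index.

Let $X'$ be a finite cover of $X$. Take a closed $\R^8$-valued 1-form $\alpha$ on
$X'$ and a section $u=(s,r)$ of $E\oplus Y$. Solving $dt=\alpha+ds$ locally, we
obtain maps $F=(t,r)$ into $S^{15}$ which differ from each other by elements of
$T^8$. They all induce the metric
\begin{equation}\label{eq:metric}
\sum_{j=1}^8\left((1+r_j)(\alpha_j+ds_j)^2+\frac{dr_j^2}{4\epsilon^2(1+r_j)}\right).
\end{equation}
Let $\A(\alpha,u)$ be the area of $X'$ in this metric.

Fix a $T^8$-invariant orthonormal frame of $TS^n$ along
$\{|r|\le\frac12\}\subset S^{15}$, depending on $\epsilon$ only through the
scaling. We take its first eight vectors along the $\partial/\partial t_j$ and
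the next seven tangent to $S^{15}$. In this frame $\theta$ and $\omega$ are
globally defined on $X'$. So are the normal bundle and, when $F$ is minimal, the
form $Q$. The proof of Lemma \ref{lem:compare} uses nothing else, so the lemma
applies to $F$.

Say that $(\epsilon,\alpha,u)$ is \textit{admissible} if
\[
\epsilon+\|\alpha-a^0\|_{C^1}+\|s\|_{C^2}+\|r\|_{C^0}
+\epsilon^{-1}\|dr\|_{C^1}<\eta_1 .
\]
By (F1), the tangent planes of $f_0$ embed $X$ in the Grassmannian
$\mathrm{Gr}_2(\R^n)$ of unoriented planes.

\begin{lemma}\label{lem:admissible}
If $\eta_1$ is small enough, independently of $X'$, then admissible data have the
following properties.
\begin{enumerate}
\item $F$ is an immersion, it is $\eta_0$-close to the model, and $|A|\le C$. The
variations of $u$ span a complement of its tangent plane in $TS^{15}$.
\item The map $X'\to X$ which sends a point to the point of
$X\subset\mathrm{Gr}_2(\R^n)$ nearest to the image of $\theta$ is a local
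diffeomorphism, homotopic to the covering map.
\item If $\A(\alpha,\cdot)$ is stationary at $u$ under all variations
$(\dot s,\dot r)$ with $\dot s$ orthogonal to $\T$ in $L^2$, then it is stationary
under all variations, and $F$ is minimal.
\end{enumerate}
\end{lemma}

\begin{proof}
The first eight components of $\theta$ are $\sqrt{1+r_j}\,(\alpha_j+ds_j)$. The
others are linear in $\epsilon^{-1}dr$, with coefficients that are fixed smooth
functions of $r$. Thus $\|\theta-\theta_0\|_{C^1}\le C\eta_1$. By scaling,
$|\omega|\le C\epsilon$ and $|R|\le C\epsilon^2$. This proves (1) and (2).

In (3) there is a $\lambda\in\R^8$ such that the first variation in any direction
$(\dot s,\dot r)$ is $\int\langle\lambda^E,\dot s\rangle$. Write
$\lambda=\dot s+(\alpha+ds)(\xi)$, with $\dot s$ a section of $E$ and $\xi$ a
vector field on $X'$. The variation $(\dot s,-dr(\xi))$ differs from the
translation of $t$ by $\lambda$ only by the tangent field $\xi$. It therefore
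preserves area to first order, so $\int\langle\lambda^E,\dot s\rangle=0$. On the
other hand $|\dot s-\lambda^E|\le C\eta_1|\lambda|$, and the mean value of
$|\lambda^E|^2$ is at least $c|\lambda|^2$ by Proposition \ref{prop:gap}. Hence
$\lambda=0$. Minimality now follows from (1).
\end{proof}

\begin{proposition}\label{prop:base}
There are smooth admissible data $(\epsilon,a,u_*)$ on $X$ such that
$\frac{\epsilon}{2\pi}a$ has rational periods, $u_*$ is a critical point of
$\A(a,\cdot)$, and the Hessian at $u_*$ is nondegenerate on the space of
variations with $\dot s\perp\T$.
\end{proposition}

\begin{proof}
Let $a$ range over the harmonic $\R^8$-valued forms. Write $r=p+\epsilon v$,
where $p\in Y$ is constant and $v:X\to Y$ has mean zero. Then \eqref{eq:metric}
becomes
\[
\sum_j\left((1+p_j+\epsilon v_j)(a_j+ds_j)^2
+\frac{dv_j^2}{4(1+p_j+\epsilon v_j)}\right),
\]
which is smooth across $\epsilon=0$. Regard its area as a function of $(s,v,p)$,
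with $s\perp\T$, depending on the parameters $(\epsilon,a)$. Near $(s,v,p)=0$ its
$L^2$-gradient is a smooth map from $H^4$ to $H^2$, with the same linear
constraints on both sides.

For $(\epsilon,a)=(0,a^0)$ the point $(s,v,p)=0$ is critical. Indeed $f_0$ is
minimal, $v$ enters quadratically, and the derivative in the direction $p$ is
$\frac12\sum p_j\int|a_j^0|^2=\frac12\sum p_j=0$. Let $\mathcal H$ be the Hessian
at this point. In the following pairing the mixed terms involving $p$ cancel by
symmetry, and there are none between $s$ and $v$:
\[
\mathcal H\big((s,v,p),(s,v,-p)\big)
=Q_0(s)+\frac14\int|\nabla v|^2
+\frac12\int\Big|\Big(\sum p_j(a^0_j)^2\Big)^{\circ}\Big|^2 .
\]
Here $S^\circ$ is the trace-free part of $S$, and we used that the second
derivative of $\sqrt{\det(1+\tau S)}$ at $\tau=0$ is $-\frac12|S^\circ|^2$ in
dimension two. By Proposition \ref{prop:gap} and Lemma \ref{lem:basis} the right
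side is positive unless $(s,v,p)=0$. So the linearized gradient is injective. Up
to an operator of finite rank it is a direct sum of self-adjoint elliptic
operators, so it is an isomorphism.

The implicit function theorem gives a nondegenerate constrained critical point
for all $(\epsilon,a)$ near $(0,a^0)$. It tends to zero in $H^4\subset C^2$ as
$(\epsilon,a)\to(0,a^0)$. Choose $\epsilon>0$ small and $a$ close to $a^0$ such
that $\frac\epsilon{2\pi}a$ has rational periods. The data are then admissible,
and we conclude by Lemma \ref{lem:admissible}(3) and elliptic regularity.
\end{proof}

From now on $\epsilon$, $a$ and $u_*$ are fixed, and constants may depend on them.

\section{Picture on large covers}\label{sec:covers}

A section of a lifted bundle over a finite cover of $X$ is \textit{old} if it is
lifted from $X$, and \textit{new} if its sum over each fiber of the covering
vanishes. Every section splits uniquely into an old and a new part. The
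splitting is orthogonal in every $H^k$, and it is preserved by differential
operators lifted from $X$.

Fix a non-separating simple closed curve $\gamma\subset X$ and a closed annular
neighborhood $U$ of it. In Appendix \ref{app:covers} we deduce the next statement
from theorems of Magee, Puder and van Handel and of Puder and Zimhoni.

\begin{proposition}\label{prop:covers}
There is a sequence of covers $X_d\to X$, of degree $d\to\infty$, such that:
\begin{enumerate}
\item Some annulus $U_d\subset X_d$ is mapped diffeomorphically onto $U$.
\item Let $L=\nabla^*\nabla+W$, with $W$ a symmetric endomorphism, act on a
Euclidean bundle with metric connection over $X$. If the spectrum of $L$ on $\HH$
has a positive lower bound, then $L$ is positive on new sections over $X_d$ for
all large $d$.
\end{enumerate}
\end{proposition}

By Proposition \ref{prop:gap}, part (2) applies to the operator associated with
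$q_{2\delta}/(1-2\delta)$. Discarding finitely many $d$, we have
\begin{equation}\label{eq:new}
q_{2\delta}\ge0\quad\text{on new sections of $N$ over $X_d$.}
\end{equation}
In particular $X_d$ is connected, for otherwise a new locally constant section of
$\R^{n-8}$ would violate \eqref{eq:new}.

\subsection{Changing the periods}
Fix a smooth map $U\to S^1$ which equals $1$ near $\partial U$ and winds once
along an arc crossing $U$. Copy it to $U_d$ and extend it by $1$ to a map
$\kappa:X_d\to S^1$. For a positive integer $m$ let
\[
\beta=\Big(\frac{1}{m\epsilon}\,d\arg\kappa,\ 0,\dots,0\Big).
\]
This is a closed $\R^8$-valued form on $X_d$ with $\|\beta\|_{H^3}\le C/m$.

\begin{proposition}\label{prop:deform}
There is an $m_0$, independent of $d$, such that for $m\ge m_0$ there is a smooth
section $w$ of $E\oplus Y$ over $X_d$ with $\|w\|_{H^4}\le C/m$ for which
$(\epsilon,a+\beta,u_*+w)$ is admissible and defines a minimal immersion.
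\end{proposition}

\begin{proof}
Let $\mathcal E(\alpha,u)$ be the $L^2$-gradient of $\A(\alpha,\cdot)$. Its value
at a point is a smooth function of the image of that point in $X$, the 1-jet of
$\alpha$ and the 2-jet of $u$. We have $\mathcal E(a,u_*)=0$. The linearization
$\LL$ in $u$ at $(a,u_*)$ is a self-adjoint elliptic operator lifted from $X$. Let
$\Pi$ be the $L^2$-projection onto the orthogonal complement of $\T$. It is the
identity on new sections, and it is bounded on each $H^k$ uniformly in $d$.

We claim that $\Pi\LL:\Pi H^4\to\Pi H^2$ has an inverse bounded uniformly in $d$.
On old sections this follows from Proposition \ref{prop:base}, since lifting
multiplies both norms by $\sqrt d$. Now let $\dot u$ be new. The normal part of
the corresponding variation is $PV$, where $V$ is the image of $\dot u$ under an
injective bundle map $E\oplus Y\to N$ defined over $X$. So $V$ is new, and Lemma
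\ref{lem:compare} and \eqref{eq:new} give
\[
\int\langle\LL\dot u,\dot u\rangle=Q(PV)\ge q_\delta(V)
\ge\delta\|V\|_{H^1}^2\ge c\int|\dot u|^2 .
\]
Thus $\LL$ is invertible on new sections with a uniform bound in $L^2$. Summing
local elliptic estimates over the standard disks proves the claim.

Write
\[
\mathcal E(a+\beta,u_*+w)=\LL w+\mathcal M\beta+\mathcal R(\beta,w),
\]
where $\mathcal M$ is a linear first-order operator lifted from $X$, and
$\mathcal R$ vanishes to second order in the jets of $\beta$ and $w$. On each
standard disk $H^2$ is an algebra contained in $C^0$. Estimating on each disk and
summing, we find for small $\rho$ that
\[
\|\mathcal R(\beta,w)\|_{H^2}\le C\rho^2,\qquad
\|\mathcal R(\beta,w)-\mathcal R(\beta,w')\|_{H^2}\le C\rho\,\|w-w'\|_{H^4}
\]
whenever $\|\beta\|_{H^3},\|w\|_{H^4},\|w'\|_{H^4}\le\rho$. So for large $m$ the
map
\[
w\mapsto-(\Pi\LL)^{-1}\Pi\big(\mathcal M\beta+\mathcal R(\beta,w)\big)
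\]
is a contraction of a ball of radius $C/m$ in $\Pi H^4$. Its fixed point satisfies
$\Pi\mathcal E(a+\beta,u_*+w)=0$. Since $\|\beta\|_{C^1}+\|w\|_{C^2}\le C/m$, the
data are admissible for large $m$. We conclude by Lemma \ref{lem:admissible}(3)
and elliptic regularity.
\end{proof}

\subsection{Closed surfaces and their index}
Fix $m\ge m_0$ such that $\frac{m\epsilon}{2\pi}a$ has integer periods. Then there
are maps $\Theta_j:X\to S^1$ with $d\arg\Theta_j=m\epsilon a_j$. Define
\begin{align*}
\hat X&=\{(x,\zeta)\in X\times T^8:\ \zeta_j^m=\Theta_j(x)\text{ for all }j\},\\
\hat X_d&=\{(x,\zeta)\in X_d\times T^8:\ \zeta_1^m=\kappa(x)\Theta_1(x),\
\zeta_j^m=\Theta_j(x)\text{ for }j\ge2\}.
\end{align*}
These are covers of $X$ and $X_d$ of degree $m^8$, possibly disconnected. On
$\hat X_d$ we have $d\arg\zeta_j=\epsilon(a_j+\beta_j)$. So with $(s,r)=u_*+w$,
the formula
\begin{equation}\label{eq:closed}
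Z_j=\sqrt{(1+r_j)/8}\;\zeta_j\,e^{i\epsilon s_j}
\end{equation}
defines a minimal immersion $F_d:\hat X_d\to S^n$ of a closed surface. The same
formula with $(s,r)=u_*$ defines a minimal immersion $F_*:\hat X\to S^n$.

\begin{lemma}\label{lem:index}
There is an $I<\infty$ such that $F_d$ has index at most $I$ for all large $d$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:compare} it is enough to bound the index of $q_\delta$ on
$\hat X_d$.

Consider first the fiber product $W_d=\hat X\times_XX_d$. Sections of $N$ over
$W_d$ are the same as sections over $X_d$ of the direct image of $N$ under
$\hat X\to X$. Over $\HH$ this direct image is a sum of $m^8$ copies of $N$. By
Propositions \ref{prop:gap} and \ref{prop:covers}, $q_{2\delta}$ is positive on
its new sections when $d$ is large. Hence the index of $q_{2\delta}$ on $W_d$
equals its index $I_1$ on $\hat X$.

Away from the closure of $\{\kappa\ne1\}$ the covers $\hat X_d$ and $W_d$ of $X_d$
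coincide. Choose functions $\chi_1,\chi_2$ on $X_d$ with $\chi_1^2+\chi_2^2=1$,
such that $\chi_1$ vanishes near this closure and $\chi_2$ is a fixed function
supported in the interior of $U_d\cong U$. Let $\hat U\subset\hat X_d$ be the
preimage of $U_d$. For a section $V$ over $\hat X_d$,
\[
q_{2\delta}(V)=q_{2\delta}(\chi_1V)+q_{2\delta}(\chi_2V)
-(1-2\delta)\int\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)|V|^2 .
\]
Since $q_{2\delta}(\chi_2V)\ge-C\int_{\hat U}|V|^2$, it follows that
\[
q_\delta(V)\ge q_{2\delta}(\chi_1V)
+\int_{\hat U}\big(\delta|\nabla^\perp V|^2-C|V|^2\big).
\]
We may regard $\chi_1V$ as a section over $W_d$, so the first term is nonnegative
on a subspace of codimension at most $I_1$. The compact surface $\hat U$ and the
bundle over it do not depend on $d$. The Neumann spectrum on $\hat U$ is
discrete, so the second term is nonnegative on a subspace of finite codimension
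$I_2$ independent of $d$. Take $I=I_1+I_2$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:round}}
Let $X'$ be a connected component of $\hat X_d$, and let $\pi:X'\to X$ be the
covering map. Factor $F_d|_{X'}$ as a covering $q:X'\to\Sigma_d$ followed by a
simple minimal immersion of $\Sigma_d$. Normal fields lift from $\Sigma_d$ to
$X'$, so $\Sigma_d$ has index at most $I$ by Lemma \ref{lem:index}. By Lemmas
\ref{lem:compare} and \ref{lem:admissible} its second fundamental form is
uniformly bounded and its universal cover is stable. It remains to show that
$\Sigma_d$ is large.

The map in Lemma \ref{lem:admissible}(2) depends only on the image point and its
tangent plane. It therefore descends to a local diffeomorphism $p:\Sigma_d\to X$,
and $p\circ q$ is homotopic to $\pi$. So $p$ is a covering, of some degree $k$.
Thus $\Sigma_d$ is orientable and has genus $3k+1$, and $\deg\pi=k\deg q$. The
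area of $X'$ is at least $c\deg\pi$, so that of $\Sigma_d$ is at least $ck$. We
will show that $k\ge d$.

Since $\gamma$ is non-separating, there is a closed 1-form $\nu$ on $X$ with
integer periods and $\int_\gamma\nu=1$. The form $\sigma=\frac1{2\pi}d\arg Z_1$ is
defined on $\Sigma_d$, where it is closed and has integer periods. Hence
\[
\frac1{\deg\pi}\int_{X'}q^*\sigma\wedge\pi^*\nu
=\frac1k\int_{\Sigma_d}\sigma\wedge p^*\nu\ \in\ \frac1k\,\Z .
\]
By \eqref{eq:closed}, $q^*\sigma$ is the lift of the form
$\frac\epsilon{2\pi}(a_1+ds_1)+\frac1{2\pi m}d\arg\kappa$ on the connected surface
$X_d$. Up to sign, $\frac1{2\pi}d\arg\kappa$ is Poincar\'e dual to the copy of
$\gamma$ in $U_d$. So the same number equals
\[
\frac\epsilon{2\pi}\int_Xa_1\wedge\nu\ \pm\ \frac1{md},
\]
where the first term lies in $\frac1m\Z$. Multiplying by $mk$ shows that $k/d$ is
an integer. Hence $k\ge d$. \qed

\subsection{Proof of Theorem \ref{thm:embedded}}
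We first move the surfaces $\Sigma_d$ apart, and then perturb the metric near
each of them.

\vspace{5pt}
\textbf{Step 1.} We claim that for $0<\rho<1$ the image of $\Sigma_d$ can be
covered by $C\rho^{-4}$ balls of radius $\rho$, with $C$ independent of $d$. By
Proposition \ref{prop:deform}, the sum of $\|w\|^2_{C^0(D)}$ over the standard
disks $D\subset\hat X_d$ is bounded. So at most $C\rho^{-2}$ of these disks
either meet $\hat U$ or have $\|w\|_{C^0(D)}>\rho$. The image of each one is
covered by $C\rho^{-2}$ balls. The other disks are mapped to within $C\rho$ of the
fixed surface $F_*(\hat X)$, which proves the claim.

Pass to a subsequence whose images converge to a compact set $\mathcal K$ in the
Hausdorff sense. Then $\mathcal K$ obeys the same covering bound. For fixed $d$,
the rotations which make $\Sigma_d$ meet $\mathcal K$ form a set of Haar measure
at most $C_d\,\rho^{-2}\rho^{-4}\rho^{n}$ for every $\rho$, hence a null set. After
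applying rotations that tend to the identity, we may assume that the images still
converge to $\mathcal K$ and that each is disjoint from $\mathcal K$. Along a
further subsequence they have pairwise disjoint open neighborhoods $O_d$.

\vspace{5pt}
\textbf{Step 2.} Fix $d$. Since $\Sigma_d$ is simple, some small ball in $O_d$ meets
it in a single embedded disk. Let $\chi\ge0$ be supported in this ball and
positive somewhere on the disk. Multiply the metric by
$\exp(2\tau\chi\operatorname{dist}(\cdot,\Sigma_d)^2)$. The surface remains
minimal, and $Q(V)$ increases by $4\tau\int\chi|V|^2$. A nonzero Jacobi field
cannot vanish on an open set. So for small $\tau>0$ the surface becomes
nondegenerate, with unchanged index. By the implicit function theorem, every
nearby metric admits a nearby minimal immersion of $\Sigma_d$, which is again
simple and has the same index.

White \cite{Whi} proved that for a generic metric in any conformal class, every
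simple minimal immersion of a closed manifold is self-transverse. For a surface
in dimension $n\ge5$ this means that it is embedded. Choose such a metric, and
cut off the logarithm of its conformal factor away from the surface. We obtain a
function $f_d$ supported in $O_d$, as small as we wish in $C^\infty$, such that
$e^{2f_d}g_{S^n}$ admits an embedded minimal surface in $O_d$ which is smoothly
close to $\Sigma_d$ and has index at most $I$.

If the $f_d$ tend to zero fast enough, then $f=\sum f_d$ is smooth and lies in any
prescribed neighborhood of zero. The metric $e^{2f}g_{S^n}$ has the required
properties. \qed

\subsection{Proof of Theorem \ref{thm:stable}}
After scaling we may assume $|R|\le\Lambda$, with $\Lambda$ as small as we wish.
We will find the forms $\theta$ and $\omega$ on $\HH$ together with the immersion,
by a fixed point argument. A dot denotes the complex bilinear product on $\C^n$.

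\vspace{5pt}
\textbf{Step 1: the equation for $\theta$.} Write $\theta_0=\phi_0+\bar\phi_0$,
where $\phi_0$ is a nowhere vanishing holomorphic section of $K\otimes\C^n$ with
$\phi_0\cdot\phi_0=0$. Consider the holomorphic bundle
\[
B=\{\psi\in K\otimes\C^n:\ \psi\cdot\phi_0=0\}.
\]
The form $\phi_0$ takes values in the $(1,0)$-subspace of $\R^8\otimes\C$. This
subspace is isotropic, and the $(0,1)$-subspace is dual to it. So
\eqref{eq:sequence} gives $B\cong K^{\oplus(n-4)}\oplus(K\otimes E^*)$, and the
summands have weights $1$ and $\frac23$. By Lemma \ref{lem:solve}, $\dbar$ has a
linear right inverse $T$ on bounded $B$-valued $(0,1)$-forms over $\HH$, and
$\sup|TG|\le C\sup|G|$. Interior $L^p$ estimates then give
\begin{equation}\label{eq:T}
\|TG\|_{W^{1,4}(D)}\le C\sup|G|\quad\text{on every standard disk }D .
\end{equation}

Let $\xi=\bar\phi_0/(\phi_0\cdot\bar\phi_0)$. This is a section of
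$K^{-1}\otimes\C^n$ with $\xi\cdot\phi_0=1$ and $\xi\cdot\xi=0$. For small
$\psi\in B$ set
\[
\Phi(\psi)=\phi_0+\psi-\frac{\psi\cdot\psi}{2(1+\xi\cdot\psi)}\,\xi .
\]
Then $\Phi\cdot\Phi=0$, and the fiber derivative $\Phi'(\psi)$ is an isomorphism
from $B$ onto $\Phi(\psi)^\perp$. For a section $\psi$ we have
\[
\dbar\,\Phi(\psi)=\Phi'(\psi)\,\dbar\psi+\Psi(\psi),
\]
where $\Psi(\psi)=O(|\psi|^2)$ collects the terms containing $\dbar\xi$.
Differentiating $\Phi\cdot\Phi=0$ shows that $\Psi$ takes values in $\Phi^\perp$.
So does $\omega^{0,1}\Phi$, for any $\mathfrak{so}(n)$-valued 1-form $\omega$.
Therefore, for $\phi=\Phi(\psi)$, the equation
\begin{equation}\label{eq:harmonic}
d\phi+\omega\wedge\phi=0
\end{equation}
is equivalent to
\[
\dbar\psi=G(\psi,\omega):=-\Phi'(\psi)^{-1}\big(\Psi(\psi)+\omega^{0,1}\Phi(\psi)\big),
\]
and $|G(\psi,\omega)|\le C(|\psi|^2+|\omega|)$.

\vspace{5pt}
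\textbf{Step 2: the connection.} Let $(\varrho,\varphi)$ be hyperbolic polar
coordinates on $\HH$, and fix an orthonormal frame $e_0$ at a point of $M$. Given a
small continuous section $\psi$, put $\theta=\Phi(\psi)+\overline{\Phi(\psi)}$.
Define a map $F:\HH\to M$ and an orthonormal frame $e$ along it by solving, on each
ray,
\[
\partial_\varrho F=e\,\theta_\varrho,\qquad\nabla_{\partial_\varrho}e=0,
\qquad e|_{\varrho=0}=e_0 .
\]
Subscripts denote components of 1-forms. Solutions exist for all $\varrho$ because
$M$ is complete. Let $R_e$ be the curvature tensor in the frame $e$, and define
$\omega=\omega[\psi]$ by
\[
\omega_\varrho=0,\qquad
\omega_\varphi=\int_0^\varrho R_e(\theta_\varrho,\theta_\varphi)\,d\varrho .
\]
In normal coordinates this is the homotopy formula of the Poincar\'e lemma, so
there is no singularity at the origin. Since $|\theta|\le C$ and
$\int_0^\varrho\sinh\le\sinh\varrho$, we have $|\omega|\le C\Lambda$.

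\vspace{5pt}
\textbf{Step 3: the fixed point.} The map $S(\psi)=TG(\psi,\omega[\psi])$ satisfies
\[
\sup|S(\psi)|\le C_1\big(\sup|\psi|^2+\Lambda\big).
\]
For small $\Lambda$ it preserves the closed convex set of continuous sections with
$\sup|\psi|\le2C_1\Lambda$. Give this set the topology of locally uniform
convergence. By \eqref{eq:T} the image of $S$ is equicontinuous, hence relatively
compact. The map $S$ is continuous, by the continuous dependence of solutions of
ordinary differential equations and the last statement of Lemma \ref{lem:solve}.
The Schauder--Tychonoff theorem gives a fixed point $\psi$.

By \eqref{eq:T}, $\psi$ is locally $C^{0,1/2}$. If $\psi$ is locally $C^{k,1/2}$,
then so are $e$ and $\omega$, and the equation $\dbar\psi=G$ shows that $\psi$ is
locally $C^{k+1,1/2}$. Thus everything is smooth and \eqref{eq:harmonic} holds.

\vspace{5pt}
\textbf{Step 4: the immersion.} We check that $\theta$ and $\omega$ are the actual
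differential $\hat\theta$ of $F$ and connection form $\hat\omega$ in the frame $e$.
The radial components agree by construction. The real part of \eqref{eq:harmonic}
and the definition of $\omega$ say that
\[
\partial_\varrho\theta_\varphi=\partial_\varphi\theta_\varrho+\omega_\varphi\theta_\varrho,
\qquad
\partial_\varrho\omega_\varphi=R_e(\theta_\varrho,\theta_\varphi).
\]
By Cartan's structure equations, $(\hat\theta_\varphi,\hat\omega_\varphi)$ solves
the same linear system on each ray. Both solutions vanish at $\varrho=0$, so they
coincide.

Now $\phi\cdot\phi=0$ says that $F$ is conformal, and \eqref{eq:harmonic} says that
it is harmonic. By \eqref{eq:T} it is $C\Lambda$-close to the model. For small
$\Lambda$ it is therefore a minimal immersion whose induced metric is comparable to
$h_0$, hence complete. It is stable by Lemma \ref{lem:compare}. \qed

\appendix

\section{Weighted estimates in the half-plane}\label{app:dbar}

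The two lemmas below are variants of Hardy's inequality and of the weighted
Cauchy transform. We include their short proofs.

\begin{lemma}\label{lem:hardy}
If $0\le\mu<\frac12$ and $u\in C_c^\infty(\HH;\C)$, then
\[
4\int|\partial_{\bar z}u|^2y^{2\mu}\,dx\,dy
\ge\Big(\frac12-\mu\Big)^2\int|u|^2y^{2\mu-2}\,dx\,dy .
\]
\end{lemma}

\begin{proof}
After a Fourier transform in $x$ we must show, for $v\in C_c^\infty(0,\infty)$ and
$k\in\R$, that
\[
\int|v'+kv|^2y^{2\mu}\,dy\ge\Big(\frac12-\mu\Big)^2\int|v|^2y^{2\mu-2}\,dy .
\]
If $k\ge0$, integration by parts gives
\[
\operatorname{Re}\int(v'+kv)\,\bar v\,y^{2\mu-1}\,dy
\ge\Big(\frac12-\mu\Big)\int|v|^2y^{2\mu-2}\,dy,
\]
and we apply the Cauchy--Schwarz inequality. If $k<0$, then
\[
\int|v'+kv|^2y^{2\mu}\,dy
=\int\Big(|v'|^2+k^2|v|^2-\frac{2\mu k}{y}|v|^2\Big)y^{2\mu}\,dy
\ge\int|v'|^2y^{2\mu}\,dy,
\]
and we use the case $k=0$.
\end{proof}

\begin{lemma}\label{lem:solve}
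Let $0<\mu\le1$, and let $f$ be a continuous function on $\HH$ with
$|f|\le y^{-\mu-1}$. Then
\[
Tf(z)=\frac1\pi\int_\HH\Big(\frac{w-\bar w}{z-\bar w}\Big)^2\frac{f(w)}{z-w}\,dA(w),
\]
where $dA$ is Lebesgue measure, satisfies $\partial_{\bar z}Tf=f$ and
$|Tf|\le C_\mu y^{-\mu}$. If functions $f_i$ obey the same bound and converge
pointwise to $f$, then $Tf_i\to Tf$ pointwise.
\end{lemma}

\begin{proof}
By translating and scaling, the integral of the absolute value of the integrand
is at most
\[
4y^{-\mu}\int_\HH\frac{(\operatorname{Im}w)^{1-\mu}}{|i-\bar w|^2\,|i-w|}\,dA(w).
\]
This is finite, because the pole is integrable and the integrand is
$O(|w|^{-2-\mu})$ at infinity. As a function of $z\in\HH$, the kernel differs from
$1/(\pi(z-w))$ by a holomorphic function. So $\partial_{\bar z}Tf=f$ in the sense
of distributions. The last statement follows from dominated convergence.
\end{proof}

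\section{Covers without new low eigenvalues}\label{app:covers}

Here we prove Proposition \ref{prop:covers}. Let $\Gamma=\pi_1(X)$ and let
$\lambda$ be its regular representation. For a homomorphism $\sigma_d$ from
$\Gamma$ to the symmetric group on $d$ letters, let $\rho_d$ be the associated
representation on the vectors in $\C^d$ with sum zero. When $\sigma_d$ is chosen
uniformly at random and $d\to\infty$, the following are known.

\begin{itemize}
\item For every $b\in\C[\Gamma]$, $\|\rho_d(b)\|\to\|\lambda(b)\|$ in probability
(Magee, Puder and van Handel \cite{MPH}).
\item If $\gamma\ne1$ is not a proper power in $\Gamma$, the number of fixed points
of $\sigma_d(\gamma)$ converges in distribution to a Poisson variable of mean one
(Puder and Zimhoni \cite{PZ}).
\end{itemize}

Our curve $\gamma$ is primitive in homology, so it is not a proper power. Thus
$\sigma_d(\gamma)$ has a fixed point with probability tending to $1-1/e$. A
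diagonal argument over the elements $b$ with coefficients in $\mathbb Q[i]$ now
gives a deterministic sequence $\sigma_d$ such that each $\sigma_d(\gamma)$ has a
fixed point and $\|\rho_d(b)\|\to\|\lambda(b)\|$ for all $b$. Let $X_d$ be the
associated covers. The fixed point gives the annulus in part (1).

The $\rho_d$ define a $*$-homomorphism from the reduced $C^*$-algebra of $\Gamma$ to
$\prod M_{d-1}(\C)/\bigoplus M_{d-1}(\C)$. Such a map is completely contractive.
Hence
\begin{equation}\label{eq:strong}
\limsup_{d\to\infty}\Big\|\sum_gA_g\otimes\rho_d(g)\Big\|
\le\Big\|\sum_gA_g\otimes\lambda(g)\Big\|
\end{equation}
for finite sums with matrix coefficients $A_g$. By approximation the same holds
for compact operators $A_g$.

Let $L$ be as in part (2), with spectrum on $\HH$ contained in $[\beta,\infty)$,
$\beta>0$. Choose $C_0>0$ with $W\ge-C_0$, and complexify the bundle. Consider a
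function $f(t)=\chi(\sqrt{t+C_0})$, where $\chi$ is even and its Fourier transform
is smooth and compactly supported. By finite propagation speed for the wave
equation, $f(L)$ has a smooth kernel on $\HH$ supported within bounded distance of
the diagonal. Its kernel on any quotient of $\HH$ is obtained by summing over
deck transformations. Restricting to a compact fundamental domain for $\Gamma$, we
get finitely many compact operators $A_g$ such that $f(L)$ is
$\sum A_g\otimes\lambda(g)$ on $\HH$ and $\sum A_g\otimes\rho_d(g)$ on new sections
over $X_d$. So \eqref{eq:strong} gives
\[
\limsup_{d\to\infty}\|f(L)\|_{\text{new sections over }X_d}\le\|f(L)\|_{\HH} .
\]
Such functions $f$ are uniformly dense in $C_0([-C_0,\infty))$, so the inequality
holds for every $f$ in this space. Take $f$ equal to $1$ on $[-C_0,0]$ and to $0$
on $[\beta,\infty)$. The right side vanishes. Hence for large $d$ there is no new
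eigenvalue in $[-C_0,0]$, which proves part (2). \qed

\end{document}
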